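\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{claim}{Claim}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand\bR{\mathbb R}
\newcommand\bT{\mathbb T}
\newcommand\eps{\varepsilon}
\newcommand\pa{\partial}
\newcommand\bp{\bar\partial}
\newcommand\bt{\mathbf t}
\newcommand\bV{\mathbf V}
\newcommand\bF{\mathbf F}
\newcommand\cC{\mathcal C}
\newcommand\cE{\mathcal E}
\newcommand\cH{\mathcal H}
\newcommand\cL{\mathcal L}
\newcommand\cQ{\mathcal Q}
\newcommand\cS{\mathcal S}
\newcommand\cU{\mathcal U}
\newcommand\tn[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator\dv{div}
\DeclareMathOperator\diag{diag}
\DeclareMathOperator\re{Re}

\title[Compressible current-vortex sheets]{Vanishing dissipation limit to compressible current-vortex sheets}
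\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the two-dimensional non-isentropic compressible MHD system when the viscosity, heat conductivity and resistivity are proportional to a small parameter $\eps$. Consider a curved current-vortex sheet of the ideal system that satisfies the stability condition of Morando, Secchi, Trebeschi and Yuan, and across which the magnetic field keeps its direction. We prove that on a time interval independent of $\eps$ the sheet is a limit of solutions of the dissipative system, with the rate $\eps^{1/4}$ in $L^2$, and we justify the Prandtl-type description of the internal layer. No analyticity is assumed, the jumps need not be small, and the ratios of the dissipation coefficients are arbitrary.
\end{abstract}

\maketitle

\section{Introduction and main result}

The planar motion of a viscous, heat-conducting and resistive plasma is governed by the compressible magnetohydrodynamics (MHD) system. If all dissipation coefficients are multiples of one parameter $\eps>0$, it reads
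\begin{equation}\label{mhd}
\left\{
\begin{aligned}
&D\rho+\rho\dv u=0,\\
&\rho Du+\nabla q-B\cdot\nabla B=\eps\dv\mathbb S,\\
&c_V\rho D\theta+p\dv u=\eps\big(\kappa\Delta\theta+\mathbb S:\nabla u+\nu J^2\big),\\
&DB-B\cdot\nabla u+B\dv u=\eps\nu\Delta B,\qquad \dv B=0.
\end{aligned}
\right.
\end{equation}
The unknown $U=(\rho,u,\theta,B)$ consists of the density, velocity, temperature and magnetic field, and $D=\pa_t+u\cdot\nabla$. The pressure, total pressure, current and viscous stress are
\[
p=R\rho\theta,\quad q=p+\tfrac12|B|^2,\quad J=\pa_yB_1-\pa_xB_2,\quad
\mathbb S=\mu(\nabla u+\nabla u^T)+\mu'(\dv u)I.
\]
The constants $R,c_V,\mu,\kappa,\nu$ are positive and $\mu+\mu'\ge0$. The space variable $(x,y)$ ranges over $\Omega=\bT\times\bR$.

For $\eps=0$, \eqref{mhd} is the ideal MHD system. A \emph{current-vortex sheet} on $[0,T_0]$ is a weak solution $U^e$ of that system which equals classical solutions $U^\pm$ in the regions $\Omega^\pm=\{\pm(y-\varphi(t,x))>0\}$ and satisfies
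\begin{equation}\label{jump}
u^\pm\cdot(-\varphi_x,1)=\varphi_t,\qquad B^\pm\cdot(-\varphi_x,1)=0,\qquad [q]=0
\qquad\text{on }\Gamma=\{y=\varphi(t,x)\}.
\end{equation}
Here $[f]=(f^+-f^-)|_\Gamma$. The density, the temperature and the tangential components of $u$ and $B$ may all jump. We always assume that $\varphi$ is smooth, and that $U^\pm$ is smooth up to $\Gamma$, is constant for large $|y|$, and has $\rho^\pm,\theta^\pm>0$.

For $\eps>0$ the discontinuity is replaced by a layer of thickness $\sqrt\eps$ and amplitude of order one. The question studied in this paper is whether the dissipative flow still follows the ideal sheet as $\eps\to0$.

We first recall what is known. For shocks, the vanishing viscosity limit was justified by Goodman--Xin \cite{GX} in one dimension, and by Gu\`es--M\'etivier--Williams--Zumbrun \cite{GMWZ} for curved fronts under a spectral condition. For characteristic discontinuities the results mostly rely on symmetry. See Ma \cite{Ma} for contact discontinuities in one dimension, Kang--Vasseur--Wang \cite{KVW} and the recent preprint \cite{planar} for planar ones in three dimensions, and Lu \cite{Lu} for circularly symmetric vortex sheets. The large-time stability of planar vortex layers at fixed viscosity is proved in \cite{HXXY}. For curved vortex sheets, Sueur \cite{Su} stated the inviscid limit as an open problem, proved a Kato-type criterion in the incompressible case, and pointed to the compressible case. The obstacle is the same as at a no-slip wall: a shear layer of thickness $\sqrt\eps$ may have growth rates of order $\eps^{-1/2}$, cf.~\cite{Gr}.

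In ideal MHD a tangential field can stabilize a vortex sheet. Local existence of compressible current-vortex sheets in three dimensions is due to Chen--Wang \cite{CW} and Trakhinin \cite{Tr1,Tr2}. In two dimensions, after the linear analysis of Wang--Yu \cite{WY}, Morando--Secchi--Trebeschi--Yuan \cite{MSTY} proved local existence in Sobolev spaces under the condition
\begin{equation}\label{stab}
|[u_1]|<a^+|B_1^+|+a^-|B_1^-|\quad\text{on }\Gamma,\qquad
a:=\Big(\rho+\frac{|B|^2}{c_s^2}\Big)^{-1/2},
\end{equation}
where $c_s^2=(1+R/c_V)R\theta$ is the square of the sound speed; see also \cite{Zh}. These papers do not involve dissipation. Wang--Xin \cite{WX} obtained MHD contact discontinuities from a viscous non-resistive approximation. There the field crosses the front, and $u$ and $B$ do not jump.

A tangential field also stabilizes the Prandtl layer at a wall. For incompressible MHD, Liu--Xie--Yang \cite{LXY1,LXY2} proved that this layer is well-posed in Sobolev spaces and justified the expansion. They used the magnetic stream function both as a coordinate and in a change of unknowns. Huang--Liu--Yang \cite{HLY} applied this coordinate to the wall layer of \eqref{mhd}, symmetrized the resulting equations and solved them locally in time. To our knowledge, no curved compressible current-vortex sheet without symmetry has been shown to be a limit of solutions of \eqref{mhd}.

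We prove such a result under \eqref{stab} and the assumption that the field does not reverse:
\begin{equation}\label{nonrev}
B_1^+B_1^->0\quad\text{on }\Gamma.
\end{equation}
Since \eqref{mhd} is invariant under $B\mapsto-B$, we take $B_1^\pm>0$.

Let us describe the layer. Put $\delta=\sqrt\eps$, and let $z$ be the magnetic stream function divided by $\delta$. The profile is a function $w=(u_1,\theta,h)$ of $(t,x,z)\in[0,T_1]\times\bT\times\bR$. With $\bt=(1,\varphi_x)$, $g=|\bt|^2$ and $P=q^\pm|_\Gamma$, it determines a state $U^{\rm lay}=(\rho,u,\theta,B)$ by
\[
u=u_1\bt+(0,\varphi_t),\qquad B=h\bt,\qquad p=R\rho\theta=P-\tfrac12gh^2 .
\]
Set $D_0=\pa_t+u_1\pa_x+\nu gh(\pa_zh)\pa_z$ and $\Delta_0=g(h\pa_z)^2$. As shown in Section \ref{sec:pre}, the profile should solve
\begin{equation}\label{layer}
\left\{
\begin{aligned}
&\rho\,\bt\cdot D_0u+P_x-h\,\bt\cdot\pa_xB=\mu g\Delta_0u_1,\\
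&c_V\rho D_0\theta-R\theta D_0\rho=\kappa\Delta_0\theta+g^2h^2\big(\mu(\pa_zu_1)^2+\nu(\pa_zh)^2\big),\\
&D_0h-h\rho^{-1}D_0\rho-h\pa_xu_1=\nu\Delta_0h,
\end{aligned}
\right.
\end{equation}
and tend to $w^\pm=(u_1^\pm,\theta^\pm,B_1^\pm)|_\Gamma$ as $z\to\pm\infty$. This is the curved, two-sided form of the system in \cite{HLY}.

Fix smooth functions $0\le\chi_\pm(z)\le1$ with $\chi_++\chi_-=1$ and $\chi_\pm=1$ for $\pm z\ge1$. Let $\cS$ be the space of smooth functions of $(t,x,z)$ all of whose derivatives decay faster than any power of $z$. We call a solution of \eqref{layer} an \emph{admissible layer} if $w-\chi_+w^+-\chi_-w^-\in\cS$ and, for some smooth function $\sigma(t,x)$,
\begin{equation}\label{adm}
\inf_{t,x,z}\ \min\big\{p,\ \theta,\ h,\ ah-|u_1-\sigma|\big\}>0 .
\end{equation}

Our main result is the following.

\begin{thm}\label{main}
Let $U^e$ be a current-vortex sheet on $[0,T_0]$ that satisfies \eqref{stab} and \eqref{nonrev} at $t=0$. Then an admissible layer exists on $[0,T_1]$ for some $T_1\in(0,T_0]$.

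Moreover, let $w$ be any admissible layer on any interval $[0,T_1]\subset[0,T_0]$, and let $0<T<T_1$. There are constants $\eps_0,C>0$ and smooth data $U_0^\eps$, with divergence-free magnetic field, having the following property. If $0<\eps\le\eps_0$ and the initial state $U_0$ satisfies
\[
\dv B_0=0,\qquad \|U_0-U^\eps_0\|_{H^3(\Omega)}\le\eps^{12},
\]
then \eqref{mhd} has a unique solution $U^\eps\in U_0^\eps+C([0,T];H^3(\Omega))$ with $U^\eps(0)=U_0$, and:
\begin{enumerate}
\item $\rho^\eps,\theta^\eps\ge1/C$, and in $[0,T]\times\Omega$
\begin{equation}\label{point}
|U^\eps-U^e|\le C\sqrt\eps+\frac{C\eps}{\eps+|y-\varphi(t,x)|^2};
\end{equation}
\item $\|U^\eps(t)-U^e(t)\|_{L^2(\Omega)}\le C\eps^{1/4}$ on $[0,T]$, and a lower bound of the same order holds at each time at which $[U^e]\not\equiv0$;
\item there is a smooth function $Y_1(t,x,z)$ with $\pa_zY_1=1/h$ such that, uniformly for bounded $z$,
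\begin{equation}\label{prof}
U^\eps\big(t,x,\varphi(t,x)+\sqrt\eps\,Y_1(t,x,z)\big)=U^{\rm lay}(t,x,z)+O(\sqrt\eps).
\end{equation}
\end{enumerate}
\end{thm}

\begin{remark}
The velocity jump is restricted only by \eqref{stab}, which is the condition of the existence theorem in \cite{MSTY}. The other jumps are arbitrary, and no relation among $\mu,\kappa,\nu$ is needed. We take $U^\pm$ of class $C^\infty$ to avoid counting derivatives. The expansions below are truncated at an absolute order, so only a fixed number of derivatives is used.
\end{remark}

\begin{remark}
The data $U_0^\eps$ are well prepared: they already contain the layer. We do not treat discontinuous data for \eqref{mhd}. Nor do we treat reversing fields, for which the layer is exposed to the tearing instability \cite{FKR}.
\end{remark}

The heart of the proof is an $L^2$ estimate for the linearization at the layer. We use the good unknown of Alinhac \cite{Al}, built from the displacement of the field lines as in \cite{LXY1,LXY2}. At a free sheet, a singular term responsible for the Kelvin--Helmholtz instability remains. Trakhinin's secondary symmetrizer \cite{Tr1} cancels it, provided its parameter varies across the layer in the right way. However, the dissipation is not a positive form for this symmetrizer. The new point is that it is positive \emph{on solutions}, up to harmless errors (Claim \ref{claim}). To prove this we combine a G\aa rding inequality with a tangential multiplier for the slow and entropy waves, in the coordinates given by the stream function.

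Section \ref{sec:app} solves the layer equations and constructs approximate solutions of high order. Section \ref{sec:lin} proves their linear stability. The proof of Theorem \ref{main} is completed in Section \ref{sec:non}.

\section{Construction of approximate solutions}\label{sec:app}

From now on, $c$ and $C$ denote positive constants independent of $\eps$, and $e_1,e_2$ is the standard basis of $\bR^2$.

\subsection{Preliminaries and the coordinate transformation}\label{sec:pre}

For a state $U$ and a vector $V=(r,v,\vartheta,b)$, define the linear forms
\[
\dot p(V)=R\theta r+R\rho\vartheta,\quad \dot q(V)=\dot p(V)+B\cdot b,\quad
\dot s(V)=\frac{c_V\vartheta}\theta-\frac{Rr}\rho,\quad \Upsilon(V)=\frac{\dot p(V)}{\rho c_s^2}B-b .
\]
With $\Xi=(\rho,0,R\theta/c_V,B)$ and $\xi\in\bR^2$, put
\begin{align}
A(\xi)V&=(\xi\cdot v)\,\Xi+\big(0,\ \rho^{-1}(\dot q(V)\xi-(B\cdot\xi)b),\ 0,\ -(B\cdot\xi)v\big),\label{A}\\
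K(\xi)V&=\big(0,\ \rho^{-1}(\mu|\xi|^2v+(\mu+\mu')(\xi\cdot v)\xi),\ \kappa(c_V\rho)^{-1}|\xi|^2\vartheta,\ \nu|\xi|^2b\big).\nonumber
\end{align}
The evolution equations in \eqref{mhd} are then
\[
\cE(U):=DU+A(\nabla)U-\eps K(\nabla)U-\eps Q(U,\nabla U)=0,
\]
where $Q$ is quadratic in $(\nabla u,\nabla B)$. We write $V^\sharp=(v,\vartheta,b)$ for the diffused components.

Define symmetric matrices by
\begin{gather*}
S_0=\diag\big(R\theta/\rho,\ \rho I_2,\ c_V\rho/\theta,\ I_2\big),\qquad S_1V\cdot V=2\rho\,v\cdot\Upsilon(V),\\
S_*V\cdot V=\frac{\dot p(V)^2}{\rho c_s^2}+\rho|v|^2+|b|^2 .
\end{gather*}
The form $(S_0-S_*)V\cdot V$ is a positive multiple of $\dot s(V)^2$. By the Cauchy--Schwarz inequality, $|S_1V\cdot V|\le a^{-1}S_*V\cdot V$. Hence the secondary symmetrizer of \cite{Tr1},
\[
S:=S_0+\lambda S_1,
\]
is positive definite when $|\lambda|<a$. Since $\dot p(\Xi)=\rho c_s^2$, $\dot s(\Xi)=0$ and $\Upsilon(\Xi)=0$, we have
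\begin{equation}\label{Xi}
S_0\Xi\cdot V=\dot q(V),\quad S_1\Xi=0,\quad \dot s(A(\xi)V)=0,\quad \Upsilon(A(\xi)V)=(B\cdot\xi)v.
\end{equation}
It follows that for all $V$ and $V'=(r',v',\vartheta',b')$,
\begin{align}
S_0A(\xi)V\cdot V'&=\dot q(V)\,\xi\cdot v'+\dot q(V')\,\xi\cdot v-(B\cdot\xi)(b\cdot v'+v\cdot b'),\label{S0A}\\
S_1A(\xi)V\cdot V'&=(B\cdot\xi)\,S_*V\cdot V'-\dot q(V)\,\xi\cdot b'.\label{S1A}
\end{align}
In particular, if $A^\lambda(\xi)V:=A(\xi)V-\lambda(\xi\cdot b)\Xi$, then $SA^\lambda(\xi)$ is symmetric, and
\begin{equation}\label{bform}
SA^\lambda(\xi)V\cdot V=2\dot q(V)\,\xi\cdot(v-\lambda b)\qquad\text{when }B\cdot\xi=0 .
\end{equation}

Let $\nabla^\perp=(\pa_y,-\pa_x)$. If $B=\nabla^\perp\psi$, the magnetic component of $\cE(U)$ is
\begin{equation}\label{Epsi}
\cE_B=\nabla^\perp\cE_\psi,\qquad \cE_\psi:=D\psi-\eps\nu\Delta\psi .
\end{equation}
We call the first three equations of \eqref{mhd}, together with $\cE_\psi=0$, the \emph{potential form} of the system. Its unknown is $\cU=(\rho,u,\theta,\psi)$. By \eqref{jump}, the ideal solution has stream functions $\psi^\pm$ with $\psi^\pm|_\Gamma=0$ and $D\psi^\pm=0$.

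Where $h:=B_1=\pa_y\psi>0$ we take $\eta=\psi$ as a coordinate in place of $y$, following \cite{LXY1,HLY}. Write $y=Y(t,x,\eta)$, and let $\bp_t,\bp_x$ be the derivatives at fixed $\eta$. Put $\bt=(1,\bp_xY)$, $n=(-\bp_xY,1)$ and $u_n=u\cdot n$. Then $B=h\bt$, $\nabla\psi=hn$, and
\begin{equation}\label{coord}
\begin{gathered}
\nabla=e_1\bp_x+hn\,\pa_\eta,\qquad B\cdot\nabla=h\bp_x,\\
D=\bp_t+u_1\bp_x+(D\psi)\pa_\eta,\qquad D\psi=h(u_n-\bp_tY).
\end{gathered}
\end{equation}
Let $z=\eta/\delta$, $w=(u_1,\theta,h)$ and $X=(Y,q,u_n,w)$. The potential form is equivalent to
\begin{equation}\label{flux}
{\rm(a)}\ \ \pa_z(Y,q)=\delta\mathcal N[X],\qquad
{\rm(b)}\ \ u_n=\bp_tY+\delta\mathcal M[X],\qquad
{\rm(c)}\ \ \mathcal P[X]=0,
\end{equation}
where
\begin{gather*}
\mathcal N=h^{-1}\big(1,\ -\rho Du_2+h\bp_xB_2+\eps(\dv\mathbb S)_2\big),\qquad \mathcal M=\nu h^{-1}\delta J,\\
\mathcal P=\begin{pmatrix}
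\rho\,\bt\cdot Du+\bp_xq-h\,\bt\cdot\bp_xB-\eps\,\bt\cdot\dv\mathbb S\\
c_V\rho D\theta-R\theta D\rho-\eps(\kappa\Delta\theta+\mathbb S:\nabla u+\nu J^2)\\
Dh-h\rho^{-1}D\rho-h\bp_xu_1-\eps\nu\Delta h
\end{pmatrix}.
\end{gather*}
In these expressions one substitutes
\begin{gather*}
u=u_1\bt+u_ne_2,\qquad B=h\bt,\qquad \rho=(q-\tfrac12|B|^2)/(R\theta),\\
\delta\nabla=\delta e_1\bp_x+hn\,\pa_z,\qquad D=\bp_t+u_1\bp_x+\nu(\delta J)\pa_z .
\end{gather*}
Indeed, the first equation of (a) says that $h=\pa_y\psi$, and (b) says that $\cE_\psi=0$. These imply the induction equation for $B_1$, by which the last line of (c) is equivalent to the continuity equation. What remains are the temperature equation and the scalar products of the momentum equation with $e_2$ and $\bt$.

We record two consequences. First, $\mathcal N,\mathcal M,\mathcal P$ are smooth functions of $\delta$ and of finitely many $(t,x,z)$-derivatives of $X$, up to and including $\delta=0$. For $\delta=0$ and $(Y,q,u_n)=(\varphi,P,\varphi_t)$, equation (c) is \eqref{layer}. In particular $w^\pm$ solve \eqref{layer}. Second, the equivalence above uses a fixed number of differentiations and algebraic operations. Thus, if (a) is written as $\pa_\eta(Y,q)=\mathcal N$, the residuals of either form are linear combinations of finitely many derivatives of the residuals of the other. The coefficients are smooth functions of $\delta$ and of finitely many $(t,x,\eta)$-derivatives of $X$.

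\subsection{Well-posedness of the layer system}

\begin{lemm}\label{linlayer}
Let $A_0,A_1,K_0,C_0,C_1$ be matrices on $[0,T_1]\times\bT\times\bR$, bounded with all derivatives. Assume that $A_0,A_1,K_0$ are symmetric and $A_0,K_0\ge cI$. For $f\in\cS$ and rapidly decreasing smooth initial data, the system
\[
A_0\pa_tw+A_1\pa_xw-K_0\pa_z^2w+C_1\pa_zw+C_0w=f
\]
has a unique solution in $C([0,T_1];H^2)$, and this solution belongs to $\cS$.
\end{lemm}

\begin{proof}
Multiply by $A_0^{-1}$, apply $\pa_{x,z}^\alpha$ with $|\alpha|\le s$, and test with $A_0\pa^\alpha_{x,z}w$. The commutators are bounded by $C(\|w\|_{H^s}+\|\pa_zw\|_{H^s})$. This gives
\[
\sup_t\|w\|_{H^s}^2+\int_0^{T_1}\|\pa_zw\|_{H^s}^2dt\le C_s\Big(\|w(0)\|_{H^s}^2+\int_0^{T_1}\|f\|_{H^s}^2dt\Big).
\]
Existence follows by Friedrichs regularization, and uniqueness from the case $s=0$. Conjugation by the bounded weight $(1+z^2)^k(1+\iota z^2)^{-k}$ changes only $C_0$ and $C_1$, by terms bounded with all derivatives uniformly in $\iota\in(0,1]$. Letting $\iota\to0$ gives the decay. Time derivatives are obtained from the equation.
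\end{proof}

\begin{prop}\label{exlayer}
If \eqref{stab} and \eqref{nonrev} hold at $t=0$, an admissible layer exists on some interval $[0,T_1]$.
\end{prop}

\begin{proof}
We symmetrize \eqref{layer}, as is done for the wall layer in \cite{HLY}. From $R\rho\theta=P-\frac12gh^2$ we get
\[
-\rho^{-1}D_0\rho=\theta^{-1}D_0\theta+ghp^{-1}D_0h+(\text{a smooth function of }t,x,w).
\]
Multiplying the three equations by $1$, $1/\theta$ and $g$ therefore yields
\begin{equation}\label{symlayer}
A_0\pa_tw+A_1\pa_xw-K_0\pa_z^2w=f(t,x,w,\pa_zw),
\end{equation}
where $f$ is smooth, $K_0=gh^2\diag(\mu g,\kappa/\theta,\nu g)$, and
\[
A_0=\begin{pmatrix}\rho g&0&0\\0&(c_V+R)\rho/\theta&gh/\theta\\0&gh/\theta&g+g^2h^2/p\end{pmatrix},\qquad
A_1=u_1A_0-gh\begin{pmatrix}0&0&1\\0&0&0\\1&0&0\end{pmatrix}.
\]
The lower block of $A_0$ has determinant $(c_V+R)\rho g/\theta+c_Vg^2h^2/(R\theta^2)$. So $A_0$ and $K_0$ are positive definite when $p,\theta,h>0$.

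Next we choose the data. At $t=0$ let $\beta=[u_1]/(a^+B_1^++a^-B_1^-)$, so that $|\beta|<1$, and put
\[
\sigma(x)=u_1^+-\beta a^+B_1^+=u_1^-+\beta a^-B_1^- .
\]
Take
\[
\theta=\chi_+\theta^++\chi_-\theta^-,\qquad h=\chi_+B_1^++\chi_-B_1^-,\qquad u_1=\sigma+\beta(\chi_+-\chi_-)ah\qquad\text{at }t=0.
\]
Then $p\ge\min(p^+,p^-)$, condition \eqref{adm} holds at $t=0$, and $w=w^\pm$ for $\pm z\ge1$.

Since $w^\pm$ solve \eqref{symlayer}, the function $\tilde w=w-\chi_+w^+-\chi_-w^-$ has to solve a system with the same principal part. Its right side $\tilde f(t,x,z,\tilde w,\pa_z\tilde w)$ satisfies $\tilde f(t,x,z,0,0)=0$ for $|z|\ge1$. By Moser's inequalities, $\|\tilde f\|_{H^s}$ and the commutators in the proof of Lemma \ref{linlayer} are at most $C_s(1+\|\tilde w\|_{H^s}+\|\pa_z\tilde w\|_{H^s})$. Here $C_s$ depends on the solution only through $\|\tilde w\|_{H^4}$ and the lower bounds of $p,\theta,h$. Hence, for an energy $E_s\simeq\|\tilde w\|_{H^s}^2$,
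\[
\frac d{dt}E_s+c\|\pa_z\tilde w\|_{H^s}^2\le C_s(1+E_s),\qquad s\ge4 .
\]
The same bounds show that for small $T_1$ the Picard iterates are bounded in the norm $\|\tilde w\|_{L^\infty H^4}+\|\pa_z\tilde w\|_{L^2H^4}$ and contract in the corresponding $L^2$ norm. The limit is smooth on the same interval, because the last inequality is linear in $E_s$. By the mean value theorem $\tilde w$ solves a linear system as in Lemma \ref{linlayer}, so $\tilde w\in\cS$. Finally, \eqref{adm} persists if $T_1$ is small.
\end{proof}

In the rest of the paper, $w$ is a fixed admissible layer on $[0,T_1]$. Letting $z\to\pm\infty$ in \eqref{adm} gives $B_1^\pm>0$ and $|u_1^\pm-\sigma|<a^\pm B_1^\pm$ on $\Gamma$.

\subsection{The linearized ideal problem}

Let $\cL_0$ be the linearization of $\cE$ at $U^\pm$ for $\eps=0$. We omit the signs $\pm$. Choose a cutoff $0\le\chi\le1$ that equals $1$ near $\Gamma$ and is supported where $B_1>0$ and $|u_1-\sigma|<aB_1$. For $W=(\dot\rho,\dot u,\dot\theta,\dot B)$ and a scalar $\dot\psi$, set
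\begin{equation}\label{good}
Z=\pa_yU,\qquad \zeta=-\frac{\chi\dot\psi}{B_1},\qquad V=(r,v,\vartheta,b)=W+\zeta Z,\qquad \lambda=\chi\,\frac{u_1-\sigma}{B_1}.
\end{equation}

\begin{lemm}\label{outer}
Let $F,f$ be smooth in $\overline{\Omega^\pm}$, $0\le t\le T_1$, with bounded support and $F_B=\nabla^\perp f$. Let $g_1,g_2$ be smooth on $\Gamma$. There are $W,\dot\psi$, smooth in $\overline{\Omega^\pm}$ and with bounded support, such that
\begin{equation}\label{outeq}
\cL_0W=F,\qquad D\dot\psi+\dot u\cdot\nabla\psi=f,\qquad \dot B=\nabla^\perp\dot\psi\qquad\text{in }\Omega^\pm,
\end{equation}
and $[\zeta]=g_1$, $[\dot q(V)]=g_2$.
\end{lemm}

\begin{proof}
Extend $\varphi,\sigma,\rho,u,\theta,\chi$ smoothly to a short interval of negative times, keeping $D$ tangent to $\Gamma$. Extend $\psi$ by solving $D\psi=0$, and put $B=\nabla^\perp\psi$. Extend the data, keeping $F_B=\nabla^\perp f$, so that they vanish near the new initial time. We seek a solution that vanishes there too.

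For the moment treat $\dot B$ and $\dot\psi$ as independent. Put $d=\dot B-\nabla^\perp\dot\psi$ and $\alpha=(\chi/B_1)(-d_2,d_1)$. Then $\nabla\zeta-\alpha$ is linear in $(V,\dot\psi)$ and contains no derivatives, and $\dv b=\dv d+\nabla\zeta\cdot\pa_yB$. Consider
\begin{equation}\label{modif}
\cL_0W+A(\alpha)Z-\lambda(\dv d+\alpha\cdot\pa_yB)\,\Xi=F,\qquad D\dot\psi+\dot u\cdot\nabla\psi=f,
\end{equation}
with the transmission conditions
\begin{equation}\label{trans}
[\dot q(V)]=g_2,\qquad [(v-\lambda b)\cdot n]=(\pa_t+\sigma\pa_x)g_1+[f/B_1].
\end{equation}
We have $\cL_0W=\cL_0V-\zeta\cL_0Z-(D\zeta)Z-A(\nabla\zeta)Z$, and $D\zeta$ can be eliminated by the second equation. So \eqref{modif} is a system for $(V,\dot\psi)$ with principal part $\diag(D+A^\lambda(\nabla),D)$. It is symmetrized by $\diag(S,1)$. By \eqref{bform}, the boundary form is $2[\dot q(V)(v-\lambda b)\cdot n]$ up to sign. It has constant rank four and signature $(2,2)$, and it vanishes under the two homogeneous conditions \eqref{trans}. These conditions are therefore maximal nonnegative.

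We use the following result \cite{Gu,Se}. Consider a linear symmetric hyperbolic system with smooth coefficients, a boundary matrix of constant rank on the boundary, and maximal nonnegative boundary conditions. If the source is smooth and vanishes in the past, there is a solution that vanishes in the past and lies in all the anisotropic spaces $H^m_*$; in particular it is smooth. Flattening $\Gamma$, reflecting $\Omega^-$ and lifting the boundary data, we obtain a smooth solution of \eqref{modif}--\eqref{trans}. It has bounded support by finite speed of propagation.

We claim that $d=0$. Subtract $\nabla^\perp$ of the second equation in \eqref{modif} from the magnetic component of the first. By the linearization of \eqref{Epsi}, and since $B\cdot\alpha=-(\chi/B_1)\,d\cdot\nabla\psi$,
\[
Dd-d\cdot\nabla u+d\dv u+\frac\chi{B_1}(d\cdot\nabla\psi)\pa_yu
+\big\{\alpha\cdot(\pa_yu-\lambda\pa_yB)-\lambda\dv d\big\}B=0 .
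\]
Take the scalar product with $\nabla\psi$. We have $B\cdot\nabla\psi=0$ and $(Dd-d\cdot\nabla u)\cdot\nabla\psi=D(d\cdot\nabla\psi)$. So $d\cdot\nabla\psi$ solves a homogeneous linear equation along particle paths, and it vanishes. On the support of $\chi$ we then have $d=(d_1/B_1)B$, whence $B\dv d=B\cdot\nabla d+O(|d|)$. Thus $(D-\lambda B\cdot\nabla)d=O(|d|)$. This vector field is tangent to $\Gamma$, so $d=0$, and \eqref{outeq} follows.

Finally, on $\Gamma$ we now have $D\zeta=v\cdot n-f/B_1$ and $B\cdot\nabla\zeta=b\cdot n$, while $D-\lambda B\cdot\nabla$ acts on traces as $\pa_t+\sigma\pa_x$. Hence \eqref{trans} gives $(\pa_t+\sigma\pa_x)([\zeta]-g_1)=0$, so $[\zeta]=g_1$.
\end{proof}

\subsection{The matching scheme}

We shall construct $\cU^a=(\rho^a,u^a,\theta^a,\psi^a)$, and the corresponding state $U^a$, so that $\eta=\psi^a$ is a coordinate near $\Gamma$. For a small fixed $\eta_0$ and $1\le k\le4$, let $\Sigma_k$ be the strip $|\eta|\le k\eta_0$ in this coordinate. Let $\cC$ be the algebra of $\delta$-dependent smooth functions with the following bounds, uniform in $\delta$:
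\begin{itemize}
\item in $\Sigma_4$, all derivatives formed with $\bp_t,\bp_x,\delta\pa_\eta$ are bounded;
\item outside $\Sigma_1$, all derivatives in $(t,x,y)$ are bounded.
\end{itemize}
Derivatives of order zero are included. We use the same notation for functions defined only in $\Sigma_4$.

\begin{prop}\label{approx}
For small $\delta$ there is a smooth $\cU^a$ on $[0,T_1]\times\Omega$ such that:
\begin{enumerate}
\item $U^a\in\cC$, $\rho^a,\theta^a\ge c$, and $U^a=U^e$ for $|y|\ge C$;
\item in $\Sigma_4$ one has $h\ge c$ and $ah-|u_1-\sigma|\ge c$, and the functions $Y$, $\pa_\eta Y$, $\pa_\eta q$, $\pa_\eta u_n$, $\delta^{-1}D\psi$ associated with $\cU^a$ belong to $\cC$;
\item $\cE(U^a)$ and $\cE_\psi(\cU^a)$ belong to $\eps^{14}\cC$ and vanish for $|y|\ge C$;
\item $U^a$ satisfies \eqref{point} and \eqref{prof} in place of $U^\eps$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1. The outer expansion.} We look for $\cU^\pm=\sum_{j\le N}\delta^j\cU_j^\pm$, where $\cU_0^\pm$ is the ideal solution. At order $\delta^j$, $j\ge1$, the potential form is a system \eqref{outeq} for $\cU_j^\pm$ whose source is determined by the previous terms.

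Extend each $\cU_j^\pm$ smoothly across $\Gamma$. Near $\Gamma$, write $\cU^\pm$ in the coordinate given by its own stream function. This produces functions $X^\pm(t,x,\eta,\delta)$, smooth in all arguments. Let $X_j^\pm(t,x,z)$ be the coefficient of $\delta^j$ in the Taylor expansion of $X^\pm(t,x,\delta z,\delta)$. It is a polynomial in $z$, determined by $\cU_0^\pm,\dots,\cU_j^\pm$. Let $\zeta_j^\pm,V_j^\pm$ be associated with $\cU_j^\pm$ by \eqref{good}. Expanding the relation $\psi(t,x,Y)=\delta z$ and then $q(t,x,Y)$, we find for $j\ge1$
\begin{equation}\label{top}
(Y_j^\pm,q_j^\pm)=\big(\zeta_j^\pm,\dot q(V_j^\pm)\big)\big|_\Gamma+\big(\text{terms determined by }\cU_0^\pm,\dots,\cU_{j-1}^\pm\big).
\end{equation}
Suppose the outer equations hold up to order $j$. By Section \ref{sec:pre}, the series $\sum_i\delta^iX_i^\pm$ then satisfies (b) and (c) of \eqref{flux} up to order $j$. It satisfies (a) up to order $j+1$, whatever $\cU_{j+1}^\pm$ is, because (a) carries an extra factor $\delta$.

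\textbf{Step 2. The inner expansion.} We construct the $\cU_j^\pm$ together with functions $X_j(t,x,z)$, such that $\sum_j\delta^jX_j$ satisfies \eqref{flux} order by order and
\begin{equation}\label{match}
\tilde X_j:=X_j-\chi_+X_j^+-\chi_-X_j^-\in\cS .
\end{equation}
Start from $X_0=(\varphi,P,\varphi_t,w)$, and assume that all terms of order less than $j$ are known.

Equation (a) at order $j$ is $\pa_z(Y_j,q_j)=\mathcal N_{j-1}$, with a known right side. By Step 1 and \eqref{match}, $\mathcal N_{j-1}-\pa_z(Y_j^\pm,q_j^\pm)$ decays rapidly as $z\to\pm\infty$. Hence the limits
\[
l^\pm(t,x)=\lim_{z\to\pm\infty}\Big((Y_j^\pm,q_j^\pm)(z)-\int_0^z\mathcal N_{j-1}\,dz'\Big)
\]
exist and are smooth, for any choice of $\cU_j^\pm$. By \eqref{top}, the requirement $l^+=l^-$ prescribes $[\zeta_j]$ and $[\dot q(V_j)]$. Lemma \ref{outer} gives a solution $\cU_j^\pm$ of the outer equations with these jumps. We set $(Y_j,q_j)=l^++\int_0^z\mathcal N_{j-1}\,dz'$ and define $u_{n,j}$ by (b). These components satisfy \eqref{match}. Note that $\pa_zY_1=1/h$.

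Equation (c) at order $j$ is the linearization of \eqref{layer} at $w$, applied to $w_j$, with a source that is now known. The polynomials $w_j^\pm$ solve the corresponding equations with $X_i^\pm$ in place of $X_i$. Thus $\tilde w_j$ has to solve the linearized equation with a source in $\cS$. By \eqref{symlayer} and Lemma \ref{linlayer}, there is a solution $\tilde w_j\in\cS$ on $[0,T_1]$ with zero initial data. This completes the induction.

\textbf{Step 3. The composite expansion.} For $|\eta|\le4\eta_0$ put
\[
X^a=\sum_\pm\chi_\pm(z)X^\pm(t,x,\eta,\delta)+\sum_{j\le N}\delta^j\tilde X_j(t,x,z),\qquad z=\eta/\delta .
\]
We have $(X^a,\bp_xY^a)=(X_0,\varphi_x)+O(|\eta|+\delta)$. So the inequalities \eqref{adm} hold for $X^a$ if $\eta_0$ and $\delta$ are small.

Regard $\eta$ and $z$ as independent, so that $\pa_z$ in \eqref{flux} becomes $\pa_z+\delta\pa_\eta$. Let $\mathcal R$ and $\mathcal R^\pm$ be the residuals of $X^a$ and $X^\pm$ in \eqref{flux}. The function $\mathcal R'=\mathcal R-\sum\chi_\pm\mathcal R^\pm$ is smooth in $(t,x,\eta,z,\delta)$ and decays rapidly in $z$ with all derivatives. By Step 2, the Taylor coefficients of $\delta\mapsto\mathcal R'(t,x,\delta z,z,\delta)$ vanish up to order $N$. In Taylor's formula the powers of $z$ are absorbed by the decay. So this function is $O(\delta^{N+1})$ with all its $(t,x,z)$-derivatives. The same is true of $\chi_\pm\mathcal R^\pm$: the outer equations hold up to order $N$ in $\overline{\Omega^\pm}$, and the support of $\chi_\pm$ corresponds to points within $O(\delta)$ of that set.

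For $|\eta|\ge\eta_0/2$ the terms $\tilde X_j$ are smaller than any power of $\delta$. We cut them off there, so that $X^a=X^\pm$ for $\pm\eta\ge\eta_0$. Since $\pa_\eta Y^a=1/h^a+O(\delta^N)$, we can invert $y=Y^a$ and obtain $\cU^a$ in $\Sigma_4$. It equals $\cU^\pm$ in $\Sigma_4\setminus\Sigma_1$, and we continue it by $\cU^\pm$.

Assertions (1) and (2) follow from the construction and from (a), (b). By Section \ref{sec:pre}, the residuals of the potential form lie in $\delta^{N-N_0}\cC$ for an absolute constant $N_0$. This gives (3) for $N=N_0+29$.

For (4), note that $\tilde Y_0=0$. Hence $|y-\varphi|\le C\delta(1+|z|)$ in $\Sigma_4$. For $\pm z\ge C$ the point lies in $\Omega^\pm$, and $|U^a-U^\pm|\le C(\delta+z^{-2})$ there. Outside $\Sigma_4$ we have $U^a-U^e=O(\delta)$. This proves \eqref{point}. For bounded $z$ we have $Y^a=\varphi+\delta Y_1+O(\delta^2)$, and $U^a=U^{\rm lay}+O(\delta)$ at $y=Y^a$. Since $|\nabla U^a|\le C/\delta$, \eqref{prof} follows.
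\end{proof}

\section{Stability of the linearized system}\label{sec:lin}

In this section all coefficients are evaluated at $U=U^a$, $\psi=\psi^a$, and $\cL$ is the linearization of $\cE$ at $U^a$. Our goal is the following estimate.

\begin{prop}\label{linear}
Let $T<T_1$ and let $\eps$ be small. Suppose that $t_*\le T$, that $(F,f)\in L^2(0,t_*;H^1)$ with $F_B=\nabla^\perp f$, and that $W\in C([0,t_*];H^2)$ solves $\cL W=F$, $W(0)=0$. Then
\[
\|W\|_{L^2(0,t_*;L^2)}\le C\eps^{-1}\|(F,f)\|_{L^2(0,t_*;H^1)},
\]
with $C$ independent of $\eps$ and $t_*$.
\end{prop}

For fixed $\eps$, $S_0\cL$ is a linear symmetric hyperbolic--parabolic operator with smooth coefficients. Its Cauchy problem is well-posed in every $H^s$, $s\ge0$, by the energy method \cite{Ka}. Extend $F,f$ by zero for $t>t_*$. By uniqueness and density, we may assume that they are smooth and compactly supported in $(0,T_1)\times\Omega$, and that $W$ is the smooth solution on all of $[0,T_1]$. Define $\dot\psi$ by
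\begin{equation}\label{psidot}
D\dot\psi+\dot u\cdot\nabla\psi-\eps\nu\Delta\dot\psi=f,\qquad\dot\psi(0)=0 .
\end{equation}
By \eqref{Epsi}, $\dot B-\nabla^\perp\dot\psi$ solves a homogeneous parabolic system with zero data. Hence $\dot B=\nabla^\perp\dot\psi$.

\subsection{The good unknown}

Let $0\le\chi(\eta)\le1$ equal $1$ in $\Sigma_2$ and be supported in $\Sigma_3$. Define $Z,\zeta,V,\lambda$ by \eqref{good}. Then $\lambda\in\cC$, and $S=S_0+\lambda S_1$ is uniformly positive definite. By \eqref{coord} and Proposition \ref{approx}, the class $\cC$ is stable under $\delta\pa_t$, $\delta\nabla$, $D$ and $B\cdot\nabla$. In $\Sigma_4$ we have $\pa_yn=-h(\bp_x\pa_\eta Y)e_1\in\cC$, and therefore
\begin{equation}\label{struct}
\pa_iU-n_iZ,\qquad n\cdot\pa_yu,\qquad n\cdot\pa_yB,\qquad\pa_yq,\qquad\dv u\qquad\text{belong to }\cC .
\end{equation}
Here $(\pa_1,\pa_2)=(\pa_x,\pa_y)$. Introduce $\cH_0=D+A(\nabla)$ and
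\[
\cH V=DV+\dv(v-\lambda b)\,\Xi+\big(0,\ \rho^{-1}(\nabla(\dot q(V))-B\cdot\nabla b),\ 0,\ -B\cdot\nabla v\big).
\]
If $q''$ denotes the Hessian of $q$ as a function of $U$, then
\begin{equation}\label{HH0}
\cH V-\cH_0V=-\dv(\lambda b)\,\Xi+\big(0,\ \rho^{-1}q''(V,\nabla U),\ 0,\ 0\big).
\end{equation}
Put $\bV=(V,\dot\psi)$ and $\bF=(F,\delta^{-1}f)$. We write $G_1\sim G_2$ if
\[
G_1-G_2=C_0\bV+\delta(C_1\pa_x+C_2\pa_y)V^\sharp+C_3\bF\qquad\text{with matrices }C_i\in\cC .
\]

\begin{lemm}\label{goodlem}
The quantities $\nabla\zeta$, $\delta\nabla\dot\psi$ and $\delta\dv b$ are linear combinations of $b,\dot\psi$ with coefficients in $\cC$. Moreover,
\begin{equation}\label{goodeq}
\cH V-\eps K(\nabla)V\sim0,\qquad D\dot\psi\sim0 .
\end{equation}
\end{lemm}

\begin{proof}
We have $\nabla^\perp\dot\psi=b-\zeta\pa_yB$ and $\dv b=\nabla\zeta\cdot\pa_yB$. In $\Sigma_2$, where $\dot\psi=-h\zeta$, the condition $\dv B=0$ gives
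\begin{equation}\label{bz}
b=-h\nabla^\perp\zeta,\qquad \nabla\zeta=-\frac{b_1}h\,n+\frac{b\cdot n}h\,e_1 .
\end{equation}
Outside $\Sigma_1$ all derivatives of $U$ are bounded. The first assertion follows, and with it $\delta\nabla^2\zeta\sim0$ and $\eps\Delta\dot\psi\sim0$. Also $\dot u\cdot\nabla\psi=v\cdot\nabla\psi-\zeta h\,n\cdot\pa_yu\sim0$ by \eqref{struct}. So \eqref{psidot} gives $D\dot\psi\sim0$.

Let $A'[V](\xi)$ be the derivative of $A(\xi)$ with respect to $U$ in the direction $V$. Since $\delta\nabla U$ and $\eps\nabla^2U$ lie in $\cC$,
\[
\cL V\sim\cH_0V-\eps K(\nabla)V+v\cdot\nabla U+A'[V](\nabla)U .
\]
On the other hand $\cL Z=\pa_y\cE(U)\in\cC$, and so
\[
\cL V=F+\cL(\zeta Z)\sim(D\zeta)Z+A(\nabla\zeta)Z .
\]
Outside $\Sigma_1$ these two relations and \eqref{HH0} prove \eqref{goodeq}. In $\Sigma_2$ they give, by \eqref{struct},
\begin{equation}\label{sing}
\cH_0V-\eps K(\nabla)V+(v\cdot n-D\zeta)Z+A'[V](n)Z-A(\nabla\zeta)Z\sim0 .
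\end{equation}
Substituting $\dot\psi=-h\zeta$ and $\dot u=v-\zeta\pa_yu$ in \eqref{psidot}, we obtain
\[
D\zeta-v\cdot n=\eps\nu\big(\Delta\zeta+2h^{-1}\nabla h\cdot\nabla\zeta\big)-h^{-1}(f+\zeta\pa_y\cE_\psi).
\]
Hence $(v\cdot n-D\zeta)Z\sim0$. Next let $Z'=(0,\rho^{-1}\pa_yB,0,\pa_yu)$. Using \eqref{A}, \eqref{struct} and $B\cdot n=0$, we find $A(n)Z\in\cC$ and $A(e_1)Z-(\pa_yu_1)\Xi+hZ'\in\cC$. Together with \eqref{bz}, and by differentiating \eqref{A}, this yields
\begin{align*}
A(\nabla\zeta)Z&\sim h^{-1}(b\cdot n)(\pa_yu_1)\,\Xi-(b\cdot n)Z',\\
A'[V](n)Z&\sim\big(0,\ \rho^{-1}q''(V,Z)\,n,\ 0,\ 0\big)-(b\cdot n)Z'.
\end{align*}
The terms containing $Z'$ cancel in \eqref{sing}. Finally, $\dv(b/h)=0$ by \eqref{bz}, so our choice of $\lambda$ gives
\[
\dv(\lambda b)=h^{-1}b\cdot\nabla(u_1-\sigma)\sim h^{-1}(b\cdot n)\pa_yu_1 .
\]
Comparing with \eqref{HH0}, we see that \eqref{sing} is the first relation in \eqref{goodeq}.
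\end{proof}

We also need the slow and entropy waves. At a state with $h=B_1>0$ put $n=(-B_2/h,1)$, and consider the three-dimensional space
\[
\mathbb E=\{V:\ \dot q(V)=0,\ v\cdot n=0,\ b\cdot n=0\}=\ker A(n)\cap\{b\cdot n=0\}.
\]
It is spanned by a vector $E_0$ with $\dot p=0$, $v=b=0$, and by the vectors $E_{\pm1}$ with
\[
\dot s=0,\qquad \dot p=\rho a^2|B|^2,\qquad v=\pm aB,\qquad b=-\rho a^2B .
\]
We have $\Upsilon(E_{\pm1})=B$ and $S_0E_{\pm1}\cdot V=\rho a^2B\cdot\Upsilon(V)\pm\rho aB\cdot v$. Thus $S_1E_j=(j/a)S_0E_j$ for $j=-1,0,1$. In particular the $E_j$ are $S_0$-orthogonal, and we normalize them. Let $E$ be the $6\times3$ matrix with these columns, and put $\Pi=E^TS_0$. By \eqref{Xi}--\eqref{S1A},
\begin{equation}\label{Pi}
\begin{gathered}
\Pi E=I,\qquad \Pi A(e_1)E=\diag(jah),\qquad SE=S_0E\diag(m_j),\quad m_j:=1+j\lambda/a>0,\\
\Pi A(n)=0,\qquad\Pi\,\Xi=0,\qquad\Pi(0,n,0,0)=0 .
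\end{gathered}
\end{equation}
The last line and \eqref{coord} show that in $\Sigma_4$
\begin{equation}\label{tang}
\Pi\cH_0=\Pi\big(\bp_t+(u_1+A(e_1))\bp_x\big)+(D\psi)\Pi\pa_\eta,\qquad D\psi=O(\delta).
\end{equation}
By \eqref{struct}, \eqref{HH0} and Lemma \ref{goodlem}, there is $C_0\in\cC$ such that
\begin{equation}\label{rough}
\big(\cH_0-\eps K(\nabla)\big)V\sim\delta^{-1}C_0\bV,\qquad\text{while}\qquad
\Pi\big(\cH_0-\eps K(\nabla)\big)V\sim0\ \text{ in }\Sigma_4 .
\end{equation}

\subsection{The energy estimate}

For a large constant $M$ put
\[
\omega(t)=(T_1-t)^M,\qquad\gamma(t)=-\omega'/\omega=M/(T_1-t).
\]
In the rest of this section $\|\cdot\|$ is the norm of $L^2((0,T_1)\times\Omega)$. Constants are independent of $M$ until $M$ is fixed. Write $K(\xi)=\sum K_{ij}\xi_i\xi_j$ with $K_{ij}=K_{ji}$, and set
\[
\cQ(V)=\eps\sum_{i,j}\int_0^{T_1}\!\!\int_\Omega SK_{ij}\pa_jV\cdot\pa_iV\,dx\,dy\,dt,\qquad
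\mathcal F^2=\|\omega\bF\|^2+\|\omega\nabla\bF\|^2 .
\]

\begin{proof}[Proof of Proposition \ref{linear}]
\textbf{Step 1. The estimate with $S$.} The velocity and magnetic components of $SV$ are $\rho(v+\lambda\Upsilon(V))$ and $b-\lambda\rho v$, and $S\Xi\cdot V=\dot q(V)$. Abbreviating $\dot p=\dot p(V)$ and $\dot q=\dot q(V)$, we get
\begin{align*}
S\cH V\cdot V&=SDV\cdot V+\dot q\dv(v-\lambda b)-(B\cdot\nabla v)\cdot(b-\lambda\rho v)\\
&\quad+(\nabla\dot q-B\cdot\nabla b)\cdot\Big(v-\lambda b+\frac{\lambda\dot p}{\rho c_s^2}B\Big)\\
&=\tfrac12D(SV\cdot V)+\dv\big(\dot q\,(v-\lambda b)\big)+B\cdot\nabla\big(\tfrac\lambda2S_*V\cdot V-v\cdot b\big)+O(|V|^2).
\end{align*}
The remainder is uniform in $\delta$, because only $D$ and $B\cdot\nabla$ fall on the coefficients. Recall also that $\dv B=0$ and $\dv u$ is bounded. Test the two relations \eqref{goodeq} with $\omega^2SV$ and $\omega^2\dot\psi$. There are no contributions from $t=0$ or $t=T_1$, and we obtain
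\begin{equation}\label{en1}
c\|\gamma^{1/2}\omega\bV\|^2+\cQ(\omega V)\le C\|\omega\bV\|\big(\|\omega\bV\|+\delta\|\omega\nabla V\|+\mathcal F\big).
\end{equation}

\textbf{Step 2. Second derivatives.} Differentiate the first relation in \eqref{rough}. For $i=1,2$,
\[
\big|(\cH_0-\eps K(\nabla))\pa_iV\big|\le C\big(\delta^{-1}|\nabla V|+\delta^{-2}|\bV|+\delta|\nabla^2V^\sharp|+\delta^{-1}|\bF|+|\nabla\bF|\big).
\]
Test with $S_0\pa_iV$. Since $S_0A(\xi)$ is symmetric and $-S_0K(\nabla)$ is coercive on $V^\sharp$,
\[
\frac d{dt}\sum_i\int_\Omega S_0\pa_iV\cdot\pa_iV+c\eps\|\nabla^2V^\sharp\|_{L^2}^2
\le C\big(\delta^{-1}\|\nabla V\|_{L^2}^2+\delta^{-3}\|\bV\|_{L^2}^2+\delta^{-1}\|\bF\|_{H^1}^2\big).
\]
Multiply by $\eps^2\omega^2$ and integrate in time. As $\omega$ is decreasing, this bounds $\eps^3\|\omega\nabla^2V^\sharp\|^2$ by $C\delta(\eps\|\omega\nabla V\|^2+\|\omega\bV\|^2+\mathcal F^2)$. Using \eqref{rough} once more, and Lemma \ref{goodlem}, we conclude that
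\begin{equation}\label{en2}
\eps\|\omega\cH_0V\|^2+\eps\|\omega\dv b\|^2\le C\delta\,\eps\|\omega\nabla V\|^2+C\|\omega\bV\|^2+C\mathcal F^2 .
\end{equation}

\textbf{Step 3. Conclusion.} The form $\cQ$ has no sign in general. We use the following inequality, which is proved in Section \ref{sec:claim}.

\begin{claim}\label{claim}
Let $\ell>0$ be sufficiently small, $M\ge\ell^{-2}$ and $\delta\le\ell$. Then
\begin{align*}
c\eps\|\omega\nabla V\|^2\le{}&\cQ(\omega V)+C\eps\big(\|\omega\cH_0V\|^2+\|\omega\dv b\|^2\big)+C\ell\|\gamma^{1/2}\omega V\|^2\\
&+C_\ell\|\omega V\|^2+C_\ell\big\|\gamma^{-1/2}\omega\,\Pi(\cH_0-\eps K(\nabla))V\big\|_{L^2(\Sigma_4)}^2 ,
\end{align*}
where $c,C$ are independent of $\ell,M,\delta$, and $C_\ell$ is independent of $M,\delta$.
\end{claim}

By the second relation in \eqref{rough} and $\gamma\ge M/T_1$, the last term is at most
\[
C_\ell M^{-1}\big(\|\omega\bV\|^2+\eps\|\omega\nabla V\|^2+\mathcal F^2\big).
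\]
Add the claim to \eqref{en1}, and use \eqref{en2} and Young's inequality. This gives
\begin{align*}
\|\gamma^{1/2}\omega\bV\|^2+\eps\|\omega\nabla V\|^2\le{}& C\ell\|\gamma^{1/2}\omega\bV\|^2+(C\delta+C_\ell M^{-1})\,\eps\|\omega\nabla V\|^2\\
&+C_\ell\big(\|\omega\bV\|^2+\mathcal F^2\big).
\end{align*}
Fix $\ell$ small, then $M$ large, and then take $\delta$ small. We get $\|\omega\bV\|\le C\mathcal F$. The weight $\omega$ is now fixed and is bounded below on $[0,T]$. Since $|W|\le C\delta^{-1}|\bV|$ and $\mathcal F\le C\delta^{-1}\|(F,f)\|_{L^2H^1}$, the proposition follows.
\end{proof}

\subsection{Positivity of the dissipation}\label{sec:claim}

We first prove the algebraic form of Claim \ref{claim}. In the next lemma $\gamma$ is a number, vectors are complex, and the dot product is bilinear. Let $\mathbb H$ be the set of unit vectors $\varsigma=(\varsigma_0,\varsigma_1,\varsigma_2)\in\bR^3$ with $\varsigma_0\ge0$. For $(\gamma,\tau,k_1)=\Lambda\varsigma$ with $\Lambda\ge0$, and for $k_2\in\bR$, put
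\[
\xi=k_1e_1+k_2hn,\quad \mathsf H=\gamma+i(\tau+k_1u_1+A(\xi)),\quad
\mathsf T(\varsigma)=\Pi\big(\varsigma_0+i\varsigma_1+i\varsigma_2(u_1+A(e_1))\big).
\]
By \eqref{Pi}, $\Pi\mathsf H=\Lambda\mathsf T(\varsigma)$.

\begin{lemm}\label{symbol}
{\rm(i)} Let $(U,\lambda)$ range over a compact set on which $\rho,\theta,B_1>0$ and $|\lambda|<a$. There are $c,C>0$ and, for each $(U,\lambda)$, a Borel function $G(\varsigma)$ with values in the diagonal $3\times3$ matrices, such that $|G|\le C$, $\re G\ge0$, and for all $V\in\mathbb C^6$
\begin{equation}\label{symb}
\re\big\{SK(\xi)V\cdot\bar V+\Pi K(\xi)V\cdot\overline{G\mathsf TV}\big\}+C|\mathsf HV|^2+C|\xi\cdot b|^2\ge c(\Lambda^2+k_2^2)|V|^2 .
\end{equation}
{\rm(ii)} For $U$ in a compact set on which $\rho,\theta>0$, and all $\gamma\ge0$, $\tau\in\bR$, $\xi\in\bR^2$,
\[
S_0K(\xi)V\cdot\bar V+\big|(\gamma+i(\tau+u\cdot\xi+A(\xi)))V\big|^2\ge c(\gamma^2+\tau^2+|\xi|^2)|V|^2 .
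\]
\end{lemm}

\begin{proof}
We start with the genuine coupling condition of Shizuta--Kawashima \cite{SK}:
\begin{equation}\label{SK}
S_0K(\xi)V\cdot\bar V>0\quad\text{if }\xi\ne0\text{ and }V\text{ is an eigenvector of }A(\xi).
\end{equation}
Indeed, the left side is at least $c|\xi|^2|V^\sharp|^2$, and $(1,0,0,0)$ is not an eigenvector by \eqref{A}. Part (ii) follows from \eqref{SK} by homogeneity and compactness.

For (i), we may assume $\Lambda^2+k_2^2=1$. Denote the first term of \eqref{symb} by $\mathsf Q_G(V)$. We show that it is positive when $V\ne0$, $\mathsf HV=0$ and $\xi\cdot b=0$.

\emph{Case $\Lambda>0$.} The eigenvalues of $A(\xi)$ are real, so $\gamma=0$ and $A(\xi)V=\beta V$ with $\beta=-(\tau+k_1u_1)$. Since $B\cdot\xi=hk_1$, the numbers $\beta$ and $B\cdot\xi$ are not both zero. In particular $\xi\ne0$.

If $\beta\ne0$, then $\dot s(V)=0$ by \eqref{Xi}, so $S_*V=S_0V$. By \eqref{S1A},
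\begin{equation}\label{prop}
SV\cdot V'=m\,S_0V\cdot V'\quad\text{whenever }\xi\cdot b'=0,
\end{equation}
with $m=1+\lambda B\cdot\xi/\beta$. Taking $V'=\bar V$ shows that $m>0$. If $\beta=0$, then \eqref{S1A} with $V'=\bar V$ gives $S_*V\cdot\bar V=0$. Hence $S_1V=0$, and \eqref{prop} holds with $m=1$.

The magnetic component of $K(\xi)\bar V$ is $\nu|\xi|^2\bar b$, so we may take $V'=K(\xi)\bar V$ in \eqref{prop}. Also $\mathsf TV=\Lambda^{-1}\Pi\mathsf HV=0$. Thus $\mathsf Q_G(V)=m\,S_0K(\xi)V\cdot\bar V>0$ by \eqref{SK}, for every $G$.

\emph{Case $\Lambda=0$.} Now $\xi=\pm hn$ and $V=E\mathsf x$ with $\mathsf x\in\mathbb C^3$. By \eqref{Pi}, $\mathsf TE=\diag(d_j)$ with $d_j=\varsigma_0+i(\varsigma_1+\varsigma_2(u_1+jah))$, and
\[
\mathsf Q_G(V)=\re\big\{\Pi K(\xi)V\cdot\overline{\diag(m_j+G_jd_j)\mathsf x}\big\}.
\]
We choose $G$ so that all $m_j+G_jd_j$ equal one number $m>0$. If no $d_j$ vanishes, take $m=\max_jm_j$ and $G_j=(m-m_j)/d_j$; then $\re G_j\ge0$. Otherwise $\varsigma_0=0$, and exactly one $d_{j_0}$ vanishes, because $ah>0$. In that case take $m=m_{j_0}$, $G_{j_0}=0$, and $G_j=(m-m_j)/d_j\in i\bR$ for $j\ne j_0$. With these choices $\mathsf Q_G(V)=m\,S_0K(\xi)V\cdot\bar V>0$ by \eqref{SK}.

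The matrix $G$ chosen at one point $(U,\lambda,\varsigma)$ keeps $\mathsf Q_G$ positive in the second case on a closed neighborhood of that point. Let $(U,\lambda,\varsigma)$ range over this neighborhood, $(\Lambda,k_2)$ over the closed half circle, and $V$ over the unit sphere. On this compact set, the continuous function $\mathsf Q_G$ is positive wherever $|\mathsf HV|^2+|\xi\cdot b|^2$ vanishes. Hence \eqref{symb} holds there for some $c,C$. Finitely many such neighborhoods cover all parameters, and we take $G$ piecewise constant.
\end{proof}

\begin{proof}[Proof of Claim \ref{claim}]
Write $\tn X^2=\|\gamma X\|^2+\|\pa_tX\|^2+\|\nabla X\|^2$ for an $\bR^6$-valued function $X$, and let $X_B$ be its magnetic component.

\textbf{Step 1. A local inequality.} Let $X$ vanish near $t=0$ and be supported in a box contained in $\Sigma_4$, with sides at most $2\ell$ in the variables $(\log(T_1-t),x,\eta/\delta)$. Put $\mathsf R_X=\Pi(\gamma+\cH_0-\eps K(\nabla))X$. We show that
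\begin{equation}\label{local}
\begin{aligned}
c\eps\tn X^2\le{}&\cQ(X)+C\eps\big(\|(\gamma+\cH_0)X\|^2+\|\dv X_B\|^2\big)\\
&+C\|\mathsf R_X\|\|X\|+C\ell\|\gamma^{1/2}X\|^2+C\|X\|^2 .
\end{aligned}
\end{equation}
A superscript $\circ$ denotes the value at a fixed point of the box. On the box, each coefficient in $\cC$ differs from its frozen value by $O(\ell)$. Moreover $\gamma=\gamma^\circ(1+O(\ell))$ and $1/\gamma^\circ=O(\ell)$. We work in the coordinates $(t,x,\eta)$, with the measure $dt\,dx\,d\eta=h\,dt\,dx\,dy$, and extend $X$ by zero to $\bR^3$. The norms in the two coordinate systems are uniformly equivalent.

Apply \eqref{symb}, for the frozen state and $\gamma=\gamma^\circ$, to the Fourier transform $\hat X(\tau,k_1,k_2)$. Then use Plancherel's theorem and \eqref{coord}. Unfreezing the coefficients, and restoring the term $(D\psi)\pa_\eta$ in $\cH_0$, costs $C\ell\eps\tn X^2$. For small $\ell$ we obtain
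\begin{equation}\label{frozen}
c\eps\tn X^2\le h^\circ\cQ(X)+I+C\eps\big(\|(\gamma+\cH_0)X\|^2+\|\dv X_B\|^2\big),
\end{equation}
where
\[
I=\eps\re\int\Pi^\circ K^\circ(\xi)\hat X\cdot\overline{G\mathsf T^\circ\hat X}\,d\tau\,dk_1\,dk_2 .
\]

To bound $I$, regard $\Lambda=|(\gamma^\circ,\tau,k_1)|$ and $G$ as Fourier multipliers in $(t,x)$, and set
\[
\mathcal T=\Pi\big(\gamma^\circ+\bp_t+(u_1+A(e_1))\bp_x\big),\qquad\Phi=\Lambda^{-1}G\,\mathcal TX .
\]
Only $\gamma$ is frozen in $\mathcal T$. Since $\re G\ge0$,
\begin{equation}\label{sign}
\re\langle\mathcal TX,\Phi\rangle\ge0 .
\end{equation}
For any matrices $C_i$ and any $X'$ supported in the box, writing the operator in divergence form gives
\[
\|\Lambda^{-1}(C_0\gamma^\circ+C_1\bp_t+C_2\bp_x)X'\|\le C\Big(\sup|C_i|+\frac1{\gamma^\circ}\sup|(\bp_t,\bp_x)C_i|\Big)\|X'\|,
\]
with suprema over the box. Apply this to $\mathcal T$, to $\mathcal T-\mathcal T^\circ$, and to $[\pa,\mathcal T]$ for $\pa\in\{\bp_x,\pa_\eta\}$; the last operator has coefficients in $\delta^{-1}\cC$. We get
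\[
\|\Phi\|\le C\|X\|,\qquad \|\pa\Phi-\Lambda^{-1}G\,\mathcal T^\circ\pa X\|\le C\ell\|\nabla X\|+C\delta^{-1}\|X\| .
\]
One integration by parts therefore gives
\[
-\eps\re\langle\Pi K(\nabla)X,\Phi\rangle=I+O\big(\ell\eps\|\nabla X\|^2+\delta\|\nabla X\|\|X\|\big).
\]
On the other hand, by \eqref{tang},
\[
\mathcal TX-\eps\Pi K(\nabla)X=\mathsf R_X+O(\ell\gamma|X|+\delta|\nabla X|).
\]
Pair this with $\Phi$ and use \eqref{sign}. It follows that
\[
I\le C\|\mathsf R_X\|\|X\|+C\ell\|\gamma^{1/2}X\|^2+C\ell\eps\|\nabla X\|^2+C\delta\|\nabla X\|\|X\| .
\]
Insert this in \eqref{frozen}, absorb the gradient terms, and divide by $h^\circ$. This proves \eqref{local}.

Now let $X$ be supported outside $\Sigma_3$, in a box with sides at most $2\ell$ in the variables $(\log(T_1-t),x,y)$. There $S=S_0$. Freezing coefficients and using Lemma \ref{symbol}(ii), we get \eqref{local} without the term containing $\mathsf R_X$.

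\textbf{Step 2. Summation.} Take a partition of unity $\sum_i\chi_i^2=1$ on $[0,T_1)\times\Omega$, with bounded overlap, subordinate to boxes of these two kinds. It is obtained by multiplying a fixed partition in $\eta$ by translates of one cutoff at scale $\ell$. The derivative of the factor depending on $\log(T_1-t)$ is at most $C\gamma/(\ell M)\le C\ell\gamma$. Hence
\[
|\nabla\chi_i|\le C_\ell\delta^{-1},\quad |[\cH_0,\chi_i]|\le C\ell\gamma+C_\ell\delta^{-1},\quad
|[\eps K(\nabla),\chi_i]X|\le C_\ell(|X|+\delta|\nabla X|).
\]
For boxes of the first kind, \eqref{tang} gives the better bound
\[
|\Pi[\cH_0,\chi_i]|\le C\ell\gamma+C_\ell .
\]
Apply \eqref{local} to $X_i=\chi_i\omega V$, noting that $(\gamma+\cH_0)(\omega V)=\omega\cH_0V$. Since $\sum_i\chi_i\nabla_{t,x,y}\chi_i=0$,
\[
\sum_i\tn{X_i}^2\ge\tn{\omega V}^2,\qquad\sum_i\cQ(X_i)\le\cQ(\omega V)+C_\ell\|\omega V\|^2 .
\]
The commutator bounds yield
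\begin{align*}
\eps\sum_i\|(\gamma+\cH_0)X_i\|^2&\le C\eps\|\omega\cH_0V\|^2+C\ell^2\eps\|\gamma\omega V\|^2+C_\ell\|\omega V\|^2,\\
\eps\sum_i\|\dv(X_i)_B\|^2&\le C\eps\|\omega\dv b\|^2+C_\ell\|\omega V\|^2,
\end{align*}
and, summing over boxes of the first kind,
\begin{align*}
\sum_i\|\mathsf R_{X_i}\|\|X_i\|\le{}& C\ell^{-1}\big\|\gamma^{-1/2}\omega\,\Pi(\cH_0-\eps K(\nabla))V\big\|_{L^2(\Sigma_4)}^2+C\ell\|\gamma^{1/2}\omega V\|^2\\
&+C_\ell\big(\|\omega V\|+\delta\|\omega\nabla V\|\big)\|\omega V\| .
\end{align*}
For small $\ell$, the term $C\ell^2\eps\|\gamma\omega V\|^2$ is absorbed by $c\eps\tn{\omega V}^2$. The last gradient term is absorbed after Young's inequality. This proves the claim.
\end{proof}

\section{Convergence for the original problem}\label{sec:non}

Take $U_0^\eps=U^a(0)$, and write $U^\eps=U^a+W$ with $W=(\dot\rho,\dot u,\dot\theta,\dot B)$ and $W_0=W(0)$. By assumption and Proposition \ref{approx},
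\begin{equation}\label{small}
\|W_0\|_{H^3}+\|\cE(U^a)\|_{H^3}+\|\cE_\psi(\cU^a)\|_{H^3}\le C\eps^{12}.
\end{equation}
For fixed $\eps$ we use the standard local theory of symmetric hyperbolic--parabolic systems \cite{Ka}. It gives a unique solution $W\in C([0,t_*];H^3)$ with $W^\sharp\in L^2(0,t_*;H^4)$. This solution can be continued as long as its $H^3$ norm is bounded and $\rho^\eps,\theta^\eps$ stay away from zero. The constraint $\dv B^\eps=0$ is preserved.

The higher derivatives of $W$ are controlled by its $L^2$ norm. The proof is the estimate of Matsumura--Nishida \cite{MN} at the scale $\eps$.

\begin{lemm}\label{high}
If $\eps$ is small and $\|W\|_{H^3}\le\eps^6$ on $[0,t_*]\subset[0,T]$, then
\[
\eps^6\sup_{t\le t_*}\|W(t)\|_{H^3}^2\le C\eps^{24}+C\eps^{-1}\|W\|_{L^2(0,t_*;L^2)}^2 .
\]
\end{lemm}

\begin{proof}
Pass to the variables $(t,x,y)/\eps$, and write $\|\cdot\|_s$ for the $H^s$ norm in the new space variables. The system becomes \eqref{mhd} with $\eps=1$, and the Sobolev constants are uniform. All derivatives of $U^a$ of positive order are $O(\delta)$, and $\|W\|_3\le\eps^5\le\delta$. Let $\mathsf r$ be the $\|\cdot\|_3$ norm of the residual of $U^a$ in the new system, and put $\mathsf D=\|W\|_3+\|\nabla W^\sharp\|_3$. With coefficients evaluated at $U^\eps$,
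\[
DW+A(\nabla)W-K(\nabla)W=\mathsf G,\qquad\|\mathsf G\|_3\le C\delta\mathsf D+\mathsf r .
\]
Here we used that $Q$ does not involve $\nabla\rho$. For $|\alpha|\le3$, the commutators of $\pa^\alpha$ with the left side are $O(\delta\mathsf D)$ in $L^2$. Also $\|\pa_tW\|_{L^\infty}\le C(\mathsf D+\mathsf r)$. Testing with $S_0(U^\eps)\pa^\alpha W$ gives
\[
\frac d{dt}\sum_{|\alpha|\le3}\int S_0\pa^\alpha W\cdot\pa^\alpha W+c\|\nabla W^\sharp\|_3^2\le C\delta\mathsf D^2+C\mathsf r\mathsf D .
\]
The velocity equation contains the term $(R\theta/\rho)\nabla\dot\rho$. Combining it with the density equation and integrating by parts, we get
\[
\frac d{dt}\sum_{|\alpha|\le2}\int\pa^\alpha\dot u\cdot\nabla\pa^\alpha\dot\rho+c\|\nabla\dot\rho\|_2^2\le C\|\nabla W^\sharp\|_3^2+C\delta\mathsf D^2+C\mathsf r\mathsf D .
\]
Add a small multiple of the second inequality to the first. For small $\delta$ this gives an energy $\mathsf E\simeq\|W\|_3^2$ with $\frac d{dt}\mathsf E+c\mathsf E\le C\|W\|_0^2+C\mathsf r^2$. In the original variables, $\tilde{\mathsf E}=\eps^2\mathsf E$ satisfies
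\[
c\eps^6\|W\|_{H^3}^2\le\tilde{\mathsf E}\le C\|W\|_{H^3}^2,\qquad
\eps\frac d{dt}\tilde{\mathsf E}+c\tilde{\mathsf E}\le C\|W\|_{L^2}^2+C\|\cE(U^a)\|_{H^3}^2 .
\]
Integrating and using \eqref{small} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The first assertion is Proposition \ref{exlayer}. For the rest, suppose that $\|W\|_{H^3}\le\eps^6$ on $[0,t_*]\subset[0,T]$. Regard $W_0$ as a function independent of time. Then $W-W_0$ vanishes at $t=0$ and solves $\cL(W-W_0)=F$, where
\[
F=-\cE(U^a)-\cL W_0-\big\{\cE(U^a+W)-\cE(U^a)-\cL W\big\}.
\]
Write $u\wedge B=u_2B_1-u_1B_2$. For divergence-free fields, $\cE_B=\pa_tB+\nabla^\perp(u\wedge B-\eps\nu J)$. Hence $F_B=\nabla^\perp f$ with
\[
f=-\cE_\psi(\cU^a)-\dot u\wedge\dot B-u^a\wedge\dot B_0-\dot u_0\wedge B^a+\eps\nu\dot J_0,
\]
where $\dot u_0,\dot B_0$ are components of $W_0$ and $\dot J_0$ is the current of $\dot B_0$.

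The coefficients of $\cL$ are $O(\delta^{-1})$ and their gradients are $O(\delta^{-2})$. The expression in braces is at least quadratic in $W$, is linear in $\nabla^2W$, and has coefficients obeying the same bounds. Since $H^3\subset W^{1,\infty}$, \eqref{small} gives
\[
\|(F,f)\|_{H^1}\le C\eps^{-1}\big(\eps^{12}+\|W\|_{H^3}^2\big)\le C\eps^{11}.
\]
By Proposition \ref{linear}, $\|W\|_{L^2(0,t_*;L^2)}\le C\eps^{10}$. Lemma \ref{high} then yields
\[
\sup_{t\le t_*}\|W(t)\|_{H^3}\le C\eps^{13/2}\le\tfrac12\eps^6
\]
for small $\eps$, with $C$ independent of $t_*$. By continuity, the solution exists on $[0,T]$ and satisfies $\|U^\eps-U^a\|_{H^3}\le\eps^6$ there.

Assertions (1) and (3) now follow from Proposition \ref{approx}. The function $U^a-U^e$ has bounded support and satisfies \eqref{point}, which gives the upper bound in (2). Finally, suppose that $[U^e](t,\cdot)\not\equiv0$. Then $|[U^e]|\ge c$ on an interval of values of $x$. Since $|\nabla U^\eps|\le C/\delta$, for each such $x$ we have $|U^\eps-U^e|\ge c/4$ on a $y$-interval of length comparable to $\delta$, on at least one side of $\Gamma$. Thus $\|U^\eps(t)-U^e(t)\|_{L^2}$ is bounded below by a multiple of $\delta^{1/2}=\eps^{1/4}$. The proof is complete.
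\end{proof}

\end{document}
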